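\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm{m}}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\hU}{\hat{U}}
\newcommand{\tD}{\tilde{\Delta}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{vol}
\newcommand{\subsec}[1]{\medskip{\begin{trivlist}\item\em\large#1\end{trivlist}}\medskip}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newtheoremstyle{numfirst}{}{}{\itshape}{}{\bfseries}{}{ }{\thmnumber{#2.\hspace{1.5mm}}\thmname{#1}.}
\theoremstyle{numfirst}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
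\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\numberwithin{equation}{subsection}

\begin{document}

\title{The geometry of finite-dimensional $\Lambda$-varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $\Lambda$-structure on a flat scheme over a number ring is a commuting family of Frobenius lifts.
We determine the generic structure of $\Lambda$-varieties that are finite-dimensional but not
necessarily of finite type. Up to algebraic extension of its function field, every such variety
is a family of tori over a family of abelian varieties over a Shimura variety, and the Frobenius
lifts act by translated isogenies and Hecke correspondences. No group, metric, polarization or
properness is assumed. As a consequence, $n$ independent integral power series in $n$ variables
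that satisfy symmetric modular equations of infinitely many prime levels are algebraic functions
on a Shimura variety.
\end{abstract}

\maketitle

\section*{Introduction}

For every prime number $p$, the substitution $q\mapsto q^p$ is an endomorphism $\psi_p$ of
$\bZ((q))$ that reduces to the Frobenius map modulo $p$. These endomorphisms commute, and so they
make $\bZ((q))$ a $\Lambda$-ring. The subring $\bZ[q^{\pm1}]$ is the standard example of a finitely
generated $\Lambda$-ring. A less familiar example is the smallest sub-$\Lambda$-ring containing the
modular function $j(q)$. It contains every $j(q^m)$ and is not finitely generated. But because of
the modular equations, its fraction field has transcendence degree $1$. Its spectrum is
generically a tower of modular curves, and $\psi_p$ is a branch of the $p$-th Hecke correspondence.

Borger has proposed that a $\Lambda$-structure be viewed as descent data to the field with one
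element \cite{BGWV,LRFOE}. He expects the $\Lambda$-schemes of finite type over $\bZ$ to come from
toric varieties. The spaces that carry the arithmetic of general varieties, namely the Witt spaces
and arithmetic jet spaces of infinite length, are very far from finite type. The example above lies
in between. It raises the question of what the finite-dimensional objects of this geometry are.
Our answer is that, generically, they are built from tori, abelian varieties and Shimura varieties,
and from nothing else.

\bigskip

To be precise, let $R$ be the ring of integers of a number field $k\subset\bC$, and let $E$ be any
infinite set of maximal ideals of $R$. A $\Lambda$-structure on a flat $R$-scheme $Z$ is a commuting
family of $R$-endomorphisms $\psi_\p$, for $\p\in E$, such that $\psi_\p$ is the $N\p$-th power
Frobenius map on the fiber over $\p$. We call $Z$ a \emph{$\Lambda$-variety of dimension $n$} if
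\begin{itemize}
\item[(i)] $Z$ and $Z_\bC$ are integral, and $k(Z)$ has transcendence degree $n$ over $k$;
\item[(ii)] some affine open subscheme of $Z$ has a map $x=(x_1,\dots,x_n)$ to $\bA^n_R$ whose
image contains the generic point of the fiber over each $\p\in E$.
\end{itemize}
Condition (ii) says that the dimension does not drop modulo $\p$.

Let $F$ be the direct limit of the function field of $Z_\bC$ under the maps $\psi_\p$, so that these
become automorphisms of $F$. Let $M$ be an algebraic closure of $F$. It is also an algebraic
closure of $\bC(x)$. By a \emph{lift} of $\psi_\p$ we mean an extension of it to an automorphism of $M$.

\begin{thmA}
Let $Z$ be a $\Lambda$-variety. Then there are
\begin{itemize}
\item[--] a Shimura variety $S$ with a generic point $s\in S(M)$,
\item[--] an abelian variety $A$ over $M_0=\overline{\bC(s)}$ with a generic point $a\in A(M)$,
\item[--] a transcendence basis $u=(u_1,\dots,u_t)$ of $M$ over $M_1=\overline{M_0(a)}$,
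\end{itemize}
such that every lift $\psi$ of every $\psi_\p$ preserves $M_0$ and $M_1$ and satisfies the following,
for some integer $r\geq1$:
\begin{enumerate}
\item the point $(s,\psi(s))$ lies on a Hecke correspondence of $S$;
\item $r\psi(a)=\varphi(a)+b$, for an isogeny $\varphi\colon A\to\psi A$ and a point $b\in(\psi A)(M_0)$;
\item $\psi(u)^r=\chi(u)\cdot c$, for an isogeny $\chi$ of $\Gm^t$ and a point $c\in\Gm^t(M_1)$.
\end{enumerate}
\end{thmA}

Each of the three parts occurs: the first for $j(q)$, the second for elliptic curves with complex
multiplication, and the third for toric varieties. The three-step shape is that of a mixed Shimura
variety, although we do not prove that the total space comes from a mixed Shimura datum. The theorem
is about function fields, and it says nothing about integral models.

\subsec{Arithmetic jet spaces}

The theorem can be read as a statement about the jet spaces of \cite{BGWV}. Let $X$ be a smooth
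affine $R$-scheme with geometrically integral fibers of dimension $n$, and let
$W_*(X)=\lim_m W_{m*}(X)$ be its $E$-typical arithmetic jet space. A closed sub-$\Lambda$-scheme
$Z\subseteq W_*(X)$ is a system of arithmetic differential equations on $X$, with one derivation for
each prime in $E$. Suppose that $Z$ and $Z_\bC$ are integral and that $Z$ dominates $X$ modulo each
$\p\in E$. Then $k(Z)$ has transcendence degree at least $n$. When equality holds, $Z$ is a
$\Lambda$-variety, after removing finitely many primes from $E$. So theorem A describes the smallest
such systems. In terms of $X$, they are commuting families of multi-valued algebraic Frobenius lifts.

\subsec{Degrees and modular equations}

The dimension of $S$ can be read off from the degrees of these correspondences. Write $K=\bC(x)$ and
\[
\deg\psi_\p=\frac{[K\cdot\psi_\p K:\psi_\p K]}{[K\cdot\psi_\p K:K]}.
\]

\begin{thmB}
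For all but finitely many $\p\in E$, we have $\deg\psi_\p=(N\p)^{\,n-\dim S}$.
\end{thmB}

The modular equations of $j$ are symmetric, so in that case $\deg\psi_p=1$. Conversely, symmetry forces
modularity in every dimension:

\begin{corC}
Let $f=(f_1,\dots,f_n)$ be power series in $\bZ[[q_1,\dots,q_n]]$ with nonzero Jacobian determinant.
Suppose that, for infinitely many primes $p$, the field $\bQ(f(q),f(q^p))$ has the same finite degree
over $\bQ(f(q))$ and over $\bQ(f(q^p))$. Then the algebraic closure of $\bC(f)$ can be identified with
that of the function field of an $n$-dimensional Shimura variety, in such a way that for each of these
primes the substitution $q\mapsto q^p$ is a branch of a Hecke correspondence.
\end{corC}

\subsec{Earlier work}

In finite type, Clauwens \cite{Clauwens} classified the $\Lambda$-structures on the affine line, and
Borger \cite{LRFOE} found strong cohomological restrictions on $\Lambda$-schemes over $\bZ$. Borger and
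de Smit \cite{BdS} related $\Lambda$-schemes over number rings to explicit class field theory. In complex
dynamics, Dinh and Sibony \cite{DS} and Ji, Song and Xie \cite{JSX} showed that commuting polarized
endomorphisms of multiplicatively independent degrees come from torus torsors over abelian varieties.
These results concern single-valued maps, and so Shimura varieties do not appear in them.

For curves, Cummins and Gannon \cite{CG} characterized Hauptmoduln by their modular equations, and
S.~Mochizuki \cite{SMochizuki} used Margulis's theorem to study \'etale correspondences. The problem of
recognizing locally symmetric varieties by their towers of covers goes back to Piatetski-Shapiro and
Shafarevich \cite{PSS}; see also Treger \cite{Treger}. In theorem A the correspondences are given only
generically, and nothing is assumed about their ramification.

\subsec{The method}

The Frobenius congruence shows that $\psi_\p$ cannot act birationally along the fibers of any invariant
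fibration (section \ref{sec:fields}). Next, because there are infinitely many primes, Willis's theory of
the scale \cite{Willis,SW} provides a second correspondence transverse to a given $\psi_\p$. This
confines the ramification of a suitable $\psi_\p$-stable tower of covers to a fixed divisor (section
\ref{sec:towers}). The rationally connected fibration and the Iitaka fibration of the tower then give the
torus and the abelian variety (sections \ref{sec:toric} and \ref{sec:abelian}). What remains is of general
type, and we uniformize it in section \ref{sec:general}. That section borrows Kazhdan's use of Bergman
kernels on infinite covers \cite{Kazhdan}. Its plan, first semisimplicity and then harmonic maps, is the
one Nadel \cite{Nadel} and Frankel \cite{Frankel} followed for compact manifolds with ample canonical bundle.

Section \ref{sec:abelian} relies on two theorems from recent preprints: the existence of good minimal models
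\cite{OAI1,HJL} and Campana's abelianity conjecture in Kodaira dimension zero \cite{OAI2}. They are stated in
\ref{subsec:inputs} and used nowhere else. For $n\leq3$ both were known earlier \cite{KMM,CC}.

\section*{Conventions}

A \emph{Shimura variety} is a complex variety $\Delta\backslash D$, where $D$ is a bounded symmetric domain,
possibly a point, and $\Delta\subset\Aut(D)$ is an arithmetic lattice. A \emph{Hecke correspondence} on it
is the image of the graph of an element of $\Aut(D)$ that commensurates $\Delta$.

Unless we say otherwise, subfields of $M$ contain $\bC$ and automorphisms fix $\bC$. An automorphism
\emph{preserves} a subfield if it maps it onto itself. We apply birational terms, such as \emph{uniruled}
and \emph{of general type}, to finitely generated field extensions. Every algebraically closed subfield of
$M$ is abstractly isomorphic to $\bC$, so theorems of complex algebraic geometry apply over it.

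\section{The function field of a $\Lambda$-variety}\label{sec:fields}

Fix a $\Lambda$-variety $Z$ of dimension $n$ and functions $x$ as in (ii). For each $\p\in E$, fix a point
$z_\p$ lying over the generic point of the fiber of $\bA^n_R$.

\subsection{} \emph{The group $\Gamma$.}
The map $\psi_\p$ acts on the local ring $\sO_{Z,z_\p}$, and we have $\psi_\p(x)\equiv x^{N\p}$. Hence it is
injective on $R[x]$. Since $\sO_{Z,z_\p}$ is a domain algebraic over $R[x]$, it is injective on
$\sO_{Z,z_\p}$. Therefore $\psi_\p$ acts on the function field $F_0$ of $Z_\bC$, and the direct limit $F$ is
algebraic over $F_0$. The free abelian group $\Gamma$ on the symbols $\psi_\p$ acts on $F$. A \emph{lift} is
an automorphism of $M$ extending an element of $\Gamma$.

A \emph{level} is a subfield of $M$ which is finitely generated over $\bC$ and over which $M$ is algebraic.

\subsection{} \emph{Valuations.}\label{subsec:valuations}
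Let $\p\in E$, and let $v$ be a valuation of $\bC$ lying over $\p$, with ring $\sO_v$ and residue field
$\kappa$ of characteristic $p$. The ring $\sO_{Z,z_\p}\otimes_R\sO_v$ is torsion free, so it is a subring of
$F_0$. Choose a minimal prime of its quotient $k(z_\p)\otimes_{R/\p}\kappa$, and a valuation ring of $M$
centered at that prime. This extends $v$ to $M$. Writing a bar for residues, we find that
$\bar x_1,\dots,\bar x_n$ are algebraically independent over $\kappa$ and that
\begin{equation}\label{eq:congruence}
\overline{\psi_\p^{\,j}(f)}=\bar f^{\,N\p^j}\qquad\text{for } f\in\sO_{Z,z_\p},\ j\geq0.
\end{equation}
The transcendence degree of a residue extension is at most that of the extension. Here the two are equal for
$M/\bC$, and so they are equal for every intermediate extension.

\subsection{} \emph{Exact automorphisms.}
Let us say that an automorphism $\alpha$ of $M$ is \emph{exact} if the following holds. Whenever
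$M'\subseteq N$ are subfields preserved by a positive power of $\alpha$, with $M'$ algebraically closed and $N$
finitely generated over $M'$, we have $N=M'$. In particular, the fixed field of an exact automorphism is $\bC$.

\begin{lemma}\label{lem:exact}
Let $v$ be as in \ref{subsec:valuations}. Suppose that for every $j\geq1$, the elements $\alpha^j(x_i)$ are
$v$-integral, and that their residues are algebraically independent over $\kappa$ and are $p^j$-th powers of
elements separable over $\kappa(\bar x)$. Then $\alpha$ is exact.
\end{lemma}
\begin{proof}
The hypothesis passes to powers, so we may assume $\alpha$ preserves $M'$ and $N$. Let $\kappa'$ be the residue
field of $M'$, and let $\Theta$ be the separable closure of $\kappa'(\bar x)$. If $N\neq M'$, there is an
element $y\in N$ whose residue is transcendental over $\kappa'$. Let $e$ be an upper bound for
$[N(x):M'(x_J)]$, where $x_J$ runs over the subsets of $x$ that are transcendence bases of $M/M'$.

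Given $j$, choose $J$ such that the residues of $\alpha^j(x_J)$ form a transcendence basis of the residue field
of $M$ over $\kappa'$. Then $x_J$ is a transcendence basis of $M/M'$. On $M'(\alpha^jx_J)$ the valuation $v$ is
the Gauss valuation, so its residue field lies in $\Theta^{p^j}$. Now $y$ lies in $\alpha^j(N(x))$, which has
degree at most $e$ over $M'(\alpha^jx_J)$. Thus $\bar y$ has degree at most $e$ over the separably closed field
$\Theta^{p^j}$. Hence $\bar y^{\,p^e}$ lies in $\bigcap_j\Theta^{p^j}=\kappa'$, a contradiction.
\end{proof}

\begin{proposition}\label{pro:exact}
\begin{enumerate}
\item Every lift of every $\psi_\p$ is exact.
\item Let $\Gamma_1\subset\Gamma$ be a finitely generated subgroup. For all but finitely many $\p\in E$, every
lift of $\delta\psi_\p^m$ is exact, for all $\delta\in\Gamma_1$ and $m\geq1$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a): Apply (\ref{eq:congruence}) and \ref{lem:exact}.

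(b): Let $\beta$ run over a finite symmetric set of generators of $\Gamma_1$. There is a nonzero $h\in R[x]$ such
that each ring $R[x,\beta x,1/h]$ is finite \'etale over $R[x,1/h]$ and \'etale over $R[\beta x]$. Suppose $h$ is
nonzero modulo $\p$. Let $\alpha\in\Gamma$ be such that $\alpha x$ is $v$-integral with algebraically independent
residues. Applying $\alpha$ to the ring above, we see that the same is true of $\alpha\beta x$, and that its
residues are separable over $\kappa(\overline{\alpha x})$. Start with $\alpha=\psi_\p^{mj}$, write $\delta^j$ as a
product of generators, and apply \ref{lem:exact}.
\end{proof}

\section{Towers}\label{sec:towers}

From now on, $\sigma\in\Gamma$ denotes one fixed generator $\psi_\p$.

\subsection{} \emph{Definition.}
An algebraic extension $L$ of a level $K$ is \emph{finitely ramified} if $K$ has a smooth model $U$ whose
normalization in every finite subextension of $L/K$ is \'etale over $U$. A \emph{tower} is a subfield
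$L\subseteq M$ which is preserved by all lifts of $\sigma$ and is a finitely ramified Galois extension of some
level $K$. We then say $L$ is a tower \emph{over} $K$. It is also a tower over any level between $K$ and $L$.

\begin{theorem}\label{thm:tower}
There exists a tower.
\end{theorem}

The proof is in \ref{subsec:proof-tower}, after two lemmas.

\subsection{} \emph{The scale.}\label{subsec:scale}
For $\alpha\in\Gamma$, let $d(\alpha)$ be the minimum of $[K\cdot\alpha K:K]$ over all levels $K\subseteq F$. We
will use the following theorem of Willis and Shalom--Willis (\cite{SW}, Theorem 2.6 and section 4, extending
\cite{Willis}). Let $H$ be a group of automorphisms of a totally disconnected locally compact group. Suppose $H$
is finitely generated abelian modulo a normal subgroup that stabilizes a compact open subgroup. Then one compact
open subgroup $O$ minimizes the index $[hO:hO\cap O]$ for all $h\in H$ at once. Further, the minimum equals
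$\prod_i s_i^{\max(\rho_i(h),0)}$, for finitely many integers $s_i\geq2$ and homomorphisms $\rho_i\colon H\to\bZ$.

The group $\Aut(M/\bC)$ is totally disconnected and locally compact, and its compact open subgroups are the
groups $\Gal(M/K)$ for levels $K$. Let $\Gamma'\subset\Gamma$ be finitely generated, and let $H$ be the group of
lifts of its elements, acting by conjugation. The compact normal subgroup $\Gal(M/F)$ of $H$ normalizes $O$, and
replacing $O$ by $O\cdot\Gal(M/F)$ does not increase the indices. So, after changing the signs of the $\rho_i$, there
is a level $K\subseteq F$ such that
\begin{equation}\label{eq:scale}
[K\cdot\alpha K:K]=d(\alpha)=\prod_i s_i^{\max(\rho_i(\alpha),0)}\qquad\text{for all }\alpha\in\Gamma'.
\end{equation}

\begin{lemma}\label{lem:transverse}
There is an element $\gamma\in\Gamma$ whose fixed field in $F$ is $\bC$ and which satisfies
\begin{equation}\label{eq:transverse}
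d(\sigma^i\gamma^j)=d(\sigma^i)\,d(\gamma^j)\qquad\text{for }i,j\in\{1,-1\}.
\end{equation}
\end{lemma}
\begin{proof}
Let $\Gamma_0$ be the set of $\gamma$ satisfying (\ref{eq:transverse}), and let $\Gamma'$ be any finitely generated
subgroup containing $\sigma$. By (\ref{eq:scale}), the set $\Gamma_0\cap\Gamma'$ is the common kernel of those
$\rho_i$ for which $\rho_i(\sigma)\neq0$. There are at most $\log_2\bigl(d(\sigma)d(\sigma^{-1})\bigr)$ of them,
and this bound does not depend on $\Gamma'$. So $\Gamma_0$ is a subgroup, and $\Gamma/\Gamma_0$ has finite rank.

Choose a finitely generated subgroup $\Gamma_1$ that spans $(\Gamma/\Gamma_0)\otimes\bQ$. For every $\p$, the group
$\Gamma_0$ then contains an element $\delta\psi_\p^m$ with $\delta\in\Gamma_1$ and $m\geq1$. Since $E$ is infinite,
we conclude by \ref{pro:exact}(b).
\end{proof}

The next lemma is a case of a theorem of Bell, Moosa and Topaz \cite{BMT}, which extends work of Jouanolou,
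Hrushovski and Cantat. We include a proof because it is short.

\begin{lemma}\label{lem:divisors}
Let $\gamma\in\Gamma$ have fixed field $\bC$, and let $K\subseteq F$ be a level. Let $X$ and $Y$ be smooth
quasi-projective models of $K$ and $K\cdot\gamma K$, and let $\pi_1,\pi_2\colon Y\to X$ be \'etale maps inducing the
inclusion and $\gamma$. Then the group of divisors $B$ on $X$ with $\pi_1^*B=\pi_2^*B$ has finite rank.
\end{lemma}
\begin{proof}
Suppose the complex span of this group is infinite-dimensional. Then so is the subspace of those $B$ whose closure in a
fixed smooth compactification is cohomologically trivial. By Hodge theory, each such $B$ is the residue of a
logarithmic $1$-form $\eta_B$, which we may take to depend linearly on $B$. The form $\pi_1^*\eta_B-\pi_2^*\eta_B$ has no
residues on $Y$. So it lies in the finite-dimensional space of $1$-forms on $Y$ with logarithmic poles at infinity.
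Therefore the space of $\gamma$-invariant elements of $\Omega_{F/\bC}$ is infinite-dimensional over $\bC$.

On the other hand, invariant elements that are independent over $\bC$ are independent over $F$. Indeed, a shortest
relation with one coefficient equal to $1$ has $\gamma$-invariant coefficients. Since $\Omega_{F/\bC}$ has dimension $n$,
this is a contradiction.
\end{proof}

\subsection{} \emph{Proof of \ref{thm:tower}.}\label{subsec:proof-tower}
Take $\gamma$ as in \ref{lem:transverse}. For a level $J\subseteq F$, write $J^+=J\cdot\gamma J$. An
\emph{equivariant $J$-algebra} is a finite \'etale $J$-algebra $P$ together with an isomorphism of $J^+$-algebras
\[
P\otimes_J J^+\cong P\otimes_{J,\gamma}J^+.
\]
Let $L(J)$ be the compositum of the images of all $J$-algebra maps $P\to M$, for all such $P$. It is Galois over $J$.

It is also finitely ramified. Indeed, choose $X$ and $Y$ as in \ref{lem:divisors} for the level $J$. Since $\pi_1$ and
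$\pi_2$ are \'etale, the reduced branch divisor $B$ of an equivariant algebra satisfies $\pi_1^*B=\pi_2^*B$. So all these
branch divisors lie in one fixed divisor, and we can apply purity of the branch locus.

Now let $J\subseteq J'\subseteq F$ be levels such that the two natural maps
\begin{equation}\label{eq:cartesian}
J'\otimes_J J^+\longrightarrow J'^+\longleftarrow J'\otimes_{J,\gamma}J^+
\end{equation}
are isomorphisms. Then every equivariant $J'$-algebra is an equivariant $J$-algebra, and the base change to $J'$ of an
equivariant $J$-algebra is an equivariant $J'$-algebra. Hence $L(J')=L(J)$.

Let $K$ satisfy (\ref{eq:scale}) for the group generated by $\sigma$ and $\gamma$. Let $Q$ be the compositum of the four
fields $K,\sigma K,\gamma K,\sigma\gamma K$. The field $K\cdot\sigma K\cdot\sigma\gamma K$ has degree at most
$d(\sigma)d(\gamma)$ over $K$, and by (\ref{eq:transverse}) its subfield $K\cdot\sigma\gamma K$ has exactly this degree.
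So this subfield contains $\sigma K$, and similarly it contains $\gamma K$. The same argument applies with $\sigma^{-1}$ in
place of $\sigma$. Therefore
\[
Q=K\cdot\sigma\gamma K=\sigma K\cdot\gamma K,\quad [Q:K]=d(\sigma)d(\gamma),\quad [Q:\sigma K]=d(\sigma^{-1})d(\gamma).
\]
Take $J'=K\cdot\sigma K$, so that $J'^+=Q$, and let $J$ be $K$ or $\sigma K$. The two descriptions of $Q$ show that both maps in
(\ref{eq:cartesian}) are surjective. The degree formulas show that $[Q:J^+]=[J':J]$, so both are isomorphisms. Thus
$L(K)=L(J')=L(\sigma K)$. Since $\sigma$ commutes with $\gamma$, every lift of $\sigma$ carries $L(K)$ onto $L(\sigma K)$. So
$L(K)$ is a tower.
\qed

\subsection{} \emph{Admissible levels and stable subfields.}\label{subsec:stable}
The compositum of two towers is a tower, and so is the image of a tower under any lift. Call a level \emph{admissible} if it
is contained in a tower. The admissible levels form a directed set, permuted by the lifts. We say a statement holds for
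\emph{large} levels, or for large towers, if it holds for all admissible levels, or all towers, containing some fixed
admissible level.

Call an algebraically closed subfield $M'$ \emph{stable} if it is preserved by all lifts and is algebraic over $K\cap M'$ for
some admissible $K$. Since $\Gal(M/F)$ preserves $M'$, this field is an algebraic closure of $F'=F\cap M'$. The lifts for
$(F',M')$ are the restrictions of the lifts for $(F,M)$, and the lifts of $\sigma$ remain exact.

If $L$ is a tower over a large level $K$, then $L\cap M'$ is a tower in $M'$ over $K'=K\cap M'$. Indeed, $K'$ is algebraically
closed in $K$, so $\Gal(M/K)$ maps onto $\Gal(M'/K')$, and hence $L\cap M'$ is Galois over $K'$. It is finitely ramified because
this can be checked after pulling back along a smooth surjection of models.

In sections \ref{sec:toric}--\ref{sec:general} we use only two facts: a tower exists, and the lifts of $\sigma$ are exact. So the
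results of those sections apply with any stable subfield in place of $M$.

\subsection{} \emph{Relative Galois groups.}\label{subsec:relative}
Let $L$ be a tower over $K$, and let $M'$ be an algebraically closed subfield preserved by the lifts of $\sigma$. The group
$\Gal(LM'/KM')$ is a quotient of the \'etale fundamental group of a smooth variety over $M'$, so it is topologically finitely
generated. Enlarging $K$ within $L$ replaces it by arbitrarily small open subgroups. By exactness,
\begin{equation}\label{eq:finite-implies-all}
\text{if $LM'$ is finitely generated over $M'$, then $M'=M$.}
\end{equation}

\section{The toric part}\label{sec:toric}

Here we remove the rationally connected directions from the tower.

\subsection{} \emph{The field $M_1$.}\label{subsec:M1}
For a level $K$, let $K^{\mathrm{mrc}}\subseteq K$ be the function field of the base of its maximal rationally connected
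fibration. It is not uniruled \cite{GHS}, and so $K\subseteq K'$ implies $K^{\mathrm{mrc}}\subseteq K'^{\,\mathrm{mrc}}$. Let $M_1$
be the algebraic closure of the union of the $K^{\mathrm{mrc}}$, for $K$ admissible. It is a stable subfield. For large $K$, the
field $K\cap M_1=K^{\mathrm{mrc}}$ is a level of $M_1$ which is not uniruled, and $KM_1/M_1$ is rationally connected.

\begin{proposition}\label{pro:toric}
There is a transcendence basis $u_1,\dots,u_t$ of $M/M_1$ whose span in the $\bQ$-vector space $M^\times/M_1^\times$ is preserved by
all lifts.
\end{proposition}
\begin{proof}
For a finite-dimensional subspace $V\subset M^\times/M_1^\times$, let $M_1(V)$ be the field generated by all representatives of
elements of $V$. Say that $V$ \emph{dominates} a tower $L$ if $L\cdot M_1(V)$ is finitely generated over $M_1(V)$.

First we show that every tower is dominated by some $V$. We may assume $L$ is a tower over a large level $K$. By Prokhorov--Shramov
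\cite{PS} and Birkar \cite{Birkar}, a finite group of birational automorphisms of a rationally connected variety has an abelian
subgroup of index at most $e$, where $e$ depends only on the dimension. This applies to each finite quotient of $\Gal(LM_1/KM_1)$.
This group is topologically finitely generated, so the intersection of its open subgroups of index at most $e$ is open, and it is
abelian. After enlarging $K$, we may therefore assume that $LM_1/KM_1$ is abelian. It is unramified over an open subset $Y$ of a
smooth projective rationally connected variety. The Picard group of $Y$ is finitely generated. So by Kummer theory, $LM_1$ lies in a
finite extension of the field obtained from $KM_1$ by adjoining all roots of all units on $Y$. Thus the span of these units dominates $L$.

Next, if $V_1$ and $V_2$ dominate $L$, then so does $V_1\cap V_2$. To see this, choose a field $N$, finitely generated over $M_1$, such
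that $L\subseteq N\cdot M_1(V_i)$ for $i=1,2$ and such that $\Xi=N^\times/M_1^\times$ spans a space containing $V_1+V_2$. The group $\Xi$ is
free abelian, being a group of divisors, and so it meets $V_1+V_2$ in a lattice. Hence the intersection of the images of $V_1$ and $V_2$
in $\Xi\otimes\bQ/\bZ$ contains the image of $V_1\cap V_2$ with finite index. The claim now follows from Kummer theory.

So there is a least subspace $V_L$ dominating $L$. It is preserved by the lifts of $\sigma$. By (\ref{eq:finite-implies-all}), $M$ is
algebraic over $M_1(V_L)$. Let $u=(u_1,\dots,u_t)$ represent a basis of $V_L$. We claim that the $u_i$ are algebraically independent over
$M_1$. The field $\bigcap_{m\geq1}M_1(u^m)$ depends only on $V_L$ and is finitely generated over $M_1$, so by exactness it equals $M_1$.
Let $Y'\subseteq\Gm^t$ be the variety over $M_1$ with generic point $u$, let $T$ be its stabilizer under translation, and let $u'$ be the
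image of $u$ in $\Gm^t/T$. Since $Y'/T$ has trivial stabilizer, the $m$-th power map sends it birationally onto its image. So
$M_1(u')=M_1(u'^m)\subseteq M_1(u^m)$ for all $m$. Hence $u'$ is defined over $M_1$, and $Y'$ is a coset of $T$. The $u_i$ are
multiplicatively independent modulo $M_1^\times$, so $T=\Gm^t$. This proves the claim.

In particular, the dimension of $V_L$ does not depend on $L$. Since $L\subseteq L'$ implies $V_L\subseteq V_{L'}$, neither does $V_L$ itself.
The lifts permute the towers, and so they preserve it.
\end{proof}

\section{The abelian part}\label{sec:abelian}

Throughout this section we assume that some admissible level, and hence every large one, is not uniruled.

\subsection{} \emph{Results from birational geometry.}\label{subsec:inputs}
We will use the following theorems.
\begin{enumerate}
\item A projective klt pair with pseudo-effective log canonical divisor has a good minimal model \cite{OAI1,HJL}. In particular, by
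\cite{BDPP}, a variety that is not uniruled has Kodaira dimension at least zero.
\item A smooth projective variety of Kodaira dimension zero has virtually abelian fundamental group \cite{OAI2}.
\item The Albanese map of such a variety is surjective with connected fibers \cite{Kawamata}.
\item In a sequence of finite covers of a klt variety, all Galois over it and \'etale in codimension one, all but finitely many of the
transition maps are \'etale (\cite{GKP}, Theorem 1.1).
\item If $m$ is large in terms of $g$, then every subvariety of the moduli space $\mathcal{A}_g(m)$ of principally polarized abelian
varieties with full level-$m$ structure is of general type \cite{Brunebarbe}.
\end{enumerate}

\subsection{} \emph{The field $M_0$.}
Let $M_0$ be the algebraic closure of the field generated by the ratios of regular pluricanonical forms of equal weight on admissible
levels. Such forms pull back under finite extensions, so $M_0$ is a stable subfield. By \ref{subsec:inputs}(a), for large $K$ the field
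$K\cap M_0$ is the function field of the base of the Iitaka fibration. Thus $K$ has Kodaira dimension $n_0$, the transcendence degree of
$M_0$, and $KM_0/M_0$ has Kodaira dimension zero. Let $Y_K$ denote a smooth projective model of $KM_0/M_0$.

\begin{lemma}\label{lem:unramified}
Every large tower $L$ is a tower over a level $K$ such that $LM_0/KM_0$ is abelian and unramified over $Y_K$.
\end{lemma}
\begin{proof}
Let $L$ be a tower over a large level $K$. Only finitely many prime divisors of $Y_K$ ramify in $LM_0$. Choose a finite Galois extension
$K'\subseteq L$ of $K$ such that they all ramify in $K'M_0$, and choose the model $Y_{K'}$ equivariantly. Its quotient by $\Gal(K'M_0/KM_0)$,
equipped with the usual branch divisor, is a klt pair of Kodaira dimension zero. Let $(Y,B)$ be a good minimal model of this pair. Then
$K_Y+B$ is $\bQ$-linearly trivial, and $Y$ is birational to $Y_K$.

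Let $\omega$ be a nonzero $m$-canonical form on $Y_K$. It has order at least zero along every divisor on every model, and positive order along
every divisor exceptional over $Y_K$. On $Y$, the effective divisor $\operatorname{div}(\omega)+mB$ is $\bQ$-linearly trivial, so it is zero.
Therefore every prime divisor of $Y$ is a prime divisor of $Y_K$, and it is unramified in $K'M_0$. By the choice of $K'$, it is unramified
in $LM_0$.

So by \ref{subsec:inputs}(d), after enlarging $K$, the extension $LM_0$ is \'etale over the normalization of $Y$ in $KM_0$, and hence over a
resolution of it. By \ref{subsec:inputs}(b), it becomes abelian after we enlarge $K$ again.
\end{proof}

\begin{proposition}\label{pro:abelian}
For large $K$, we have $KM_0=M_0(a)$, where $a$ is a generic point of an abelian variety $A$ over $M_0$. Every lift $\psi$ satisfies
statement {\rm(b)} of theorem A.
\end{proposition}
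\begin{proof}
Let $A_K$ be the Albanese variety of $Y_K$, and let $a_K\in A_K(KM_0)$ be an Albanese map. By \ref{subsec:inputs}(c), it is a generic point.
The fields $M_0(a_K)$ increase with $K$. So for large $K$ they all have the same algebraic closure $M'$, which is preserved by all lifts.
The maximal unramified abelian extension of $KM_0$ is finite over the extension generated by the division points of $a_K$. Hence
\ref{lem:unramified} and (\ref{eq:finite-implies-all}) give $M'=M$. The Albanese map is thus generically finite with connected fibers, so it is
birational.

Now fix a large $K$, and put $A=A_K$, $a=a_K$ and $K'=K\cdot\psi K$. Both $a$ and $\psi(a)$ are images of $a_{K'}$ under generically finite dominant
rational maps of abelian varieties, that is, under translates of isogenies. Eliminating $a_{K'}$ gives the required relation.
\end{proof}

\begin{proposition}\label{pro:base}
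The field $M_0$ has an admissible level of general type.
\end{proposition}
\begin{proof}
If $M_0=M$, there is nothing to prove. Otherwise, let $L$ be a tower over a large level $K$, and let $A$ be the Albanese variety of $K$ over
$K_0=K\cap M_0$. The Albanese torsor has finite order. So we can write $KM_0=M_0(a)$, where $a$ is a generic point of $A$ that has a nonzero
multiple in $A(K)$.

Let $L^\sharp$ be the extension of $L$ generated by all points of $A(M)$ that have a nonzero multiple in $A(L)$. We claim it is a tower. It is
Galois over $K$. Let $U$ be a smooth model of $K$ over which $L$ is \'etale and $A$ extends to an abelian scheme. Any point of $A(L)$ extends to a
section in codimension one on a finite \'etale cover of $U$, and its division points are unramified there. So $L^\sharp$ is \'etale over $U$, by
purity. Finally, let $\psi$ be a lift of $\sigma$. Then $A$ and $\psi A$ are isogenous over $L$, since both are isogenous to the Albanese variety
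of $K\cdot\psi K$ over its intersection with $M_0$. They therefore define the same field $L^\sharp$, and so $\psi L^\sharp=L^\sharp$.

All torsion points of $A$ are defined over the tower $L^\sharp\cap M_0$. Choose a level $K_1$ of this tower which contains $K(a)\cap M_0$ and over
which $A$ is isogenous to a principally polarized abelian variety with level-$m$ structure, $m$ large. Since
$K_0(a)\subseteq K(a)\subseteq M_0(a)$, Galois theory gives $K(a)=(K(a)\cap M_0)(a)$. So $K_1(a)$ is an admissible level containing $K$, and it has
Kodaira dimension $n_0$.

Let $K_2$ be the algebraic closure in $K_1$ of the function field of the image in $\mathcal{A}_g(m)$. It is of general type, by
\ref{subsec:inputs}(e). Let $Y$ be the geometric generic fiber of $K_1/K_2$. Over $Y$ the family $A$ is constant, being a quotient of a constant
abelian variety by a finite subgroup. So the geometric generic fiber of $K_1(a)/K_2$ is birational to the product of $Y$ and an abelian variety.
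Iitaka's easy addition formula gives $n_0\leq\kappa(Y)+(n_0-\dim Y)$, where $\kappa$ now denotes Kodaira dimension. Thus $Y$ is of general type.
Since base and fiber are both of general type, so is $K_1$ \cite{Viehweg}.
\end{proof}

\section{Towers of general type}\label{sec:general}

In this section, $L$ is a tower over a level $K$ of general type, and $n$ denotes the transcendence degree of $K$. Our goal is the following theorem.

\begin{theorem}\label{thm:shimura}
The field $K$ is the function field of a Shimura variety $S$. If $s\in S(K)$ is the generic point, then for every lift $\psi$, the point
$(s,\psi(s))$ lies on a Hecke correspondence.
\end{theorem}

The two assertions are proved in \ref{subsec:proof-shimura} and \ref{subsec:proof-hecke}. We may assume $n\geq1$.

\subsection{} \emph{Leaves.}\label{subsec:leaves}
Let $X$ be a smooth projective model of $K$. Some multiple $m_0K_X$ is the sum of a very ample divisor and an effective divisor. So there are
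$m_0$-canonical forms $\omega_0,\dots,\omega_l$ whose ratios define an embedding $X\subseteq\bP^l$. Let $U\subset X$ be an affine open subset over
which $L$ is \'etale and on which the $\omega_i$ have no common zero. Let $\bar U$ be a smooth compactification of $U$ with normal crossings
boundary $\partial U$.

Write $\sG=\Gal(L/K)$, and let $H\subseteq\Aut(L)$ be the group generated by $\sG$ and the lifts of $\sigma$. Consider the inverse limit of the complex
points of the finite covers of $U$ in $L$. Its path components, or \emph{leaves}, are Galois covering spaces of $U$, and $\sG$ permutes them
transitively. Each $h\in H$ induces a homeomorphism between two open subsets of the limit, each the preimage of a dense Zariski open subset of a
finite cover. Such an open subset meets every leaf in the complement of a proper analytic subset, which is connected. So $H$ permutes the leaves.

Fix a leaf $\hU$, and let $\Delta\subseteq\tD$ be its stabilizers in $\sG$ and $H$. Then $\Delta$ is the deck group of $\hU\to U$, and it is dense in
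$\sG$. We have $H=\tD\sG$, and $\tD$ commensurates $\Delta$. The elements of $L$ are meromorphic functions on $\hU$, and the elements of $\tD$ act by
isomorphisms between complements of analytic subsets of $\hU$.

\subsection{} \emph{An invariant measure.}\label{subsec:measure}
Let $\mu$ be the continuous pseudo-volume form $(\sum_i|\omega_i|^2)^{1/m_0}$ on $X$. Where $\mu$ is nonzero, $dd^c\log\mu$ is a multiple of the
Fubini--Study form. So $(dd^c\log\mu)^n\geq\varepsilon\mu$ there, for some $\varepsilon>0$. For $h\in\tD$, the forms $h^*\omega_i$ are holomorphic on all of
$\hU$, because regular pluricanonical forms pull back to regular forms under rational maps. Wherever $h^*\mu$ is nonzero, they define a holomorphic
map to $X$, and so $h^*\mu$ satisfies the same inequality. By the Ahlfors--Schwarz lemma, on any polydisc mapping locally isomorphically to $\hU$,
the form $h^*\mu$ is at most a fixed multiple of the Poincar\'e volume form. Put
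\[
\Psi=\sup_{h\in\tD}h^*\mu.
\]
This density on $\hU$ is lower semicontinuous, positive, locally bounded and $\tD$-invariant. Apply the estimate to the universal covers of punctured
polydiscs along $\partial U$. We find that $\Psi$ is at most a multiple of the Poincar\'e volume form of these punctured polydiscs. In particular,
$\int_U\Psi<\infty$.

\begin{proposition}\label{pro:lie}
There is a connected K\"ahler manifold $\Omega$, containing $\hU$ as an open subset of full measure, on which $\tD$ acts faithfully by holomorphic
isometries. The closure $G$ of $\tD$ in the isometry group is a Lie group, and $\Delta$ is a lattice in $G$.
\end{proposition}
\begin{proof}
Let $\sH$ be the space of holomorphic $m$-canonical forms $\omega$ on $\hU$ such that $\int|\omega|^2\Psi^{1-m}$ is finite. Since $\Psi$ is locally bounded,
it is a Hilbert space on which evaluation at points is continuous. Locally square-integrable holomorphic functions extend across analytic subsets, so
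$\tD$ acts unitarily on $\sH$.

For large $m$, the space $\sH$ separates $1$-jets at any two points of $\hU$. Indeed, take a function $\lambda\leq0$ on $X$ which has singularities
$(n+1)\log|z|^2$ at the images of the two points and is smooth elsewhere. We can choose it with $dd^c\lambda$ bounded below independently of the points. For
large $m$, the metric $\mu^{1-m}e^{-\lambda}$ on $(m-1)K_{\hU}$ then has curvature at least the Fubini--Study form. The manifold $\hU$ is Stein, so H\"ormander's
estimate \cite{Demailly} gives forms with prescribed $1$-jets at the two points and with $\int|\omega|^2\mu^{1-m}$ finite. They lie in $\sH$, because $\Psi\geq\mu$.

Thus evaluation gives an equivariant injective immersion $\hU\to\bP(\sH^*)$. The germs of $n$-dimensional complex submanifolds of $\bP(\sH^*)$ form a complex
manifold, which is Hausdorff by the identity theorem. It carries the Fubini--Study metric and an action of $\tD$, and it contains $\hU$ as an open subset. Let
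$\Omega$ be the union of the translates $h\hU$. Each translate meets $\hU$ outside a proper analytic subset. So $\Omega$ is connected, hence second countable, and
$\hU$ has full measure in it.

The isometry group of a connected Riemannian manifold is a Lie group acting properly, so the same is true of $G$. The forms $\omega_i$ extend to $\Omega$, and
there $\Psi=\sup_{g\in G}g^*\mu$ is $G$-invariant. The subgroup $\Delta$ is discrete, since it acts properly discontinuously on $\hU$. Finally, decompose
$\Psi$ into invariant measures on the $G$-orbits. Since $\Delta\backslash\Omega$ has finite volume, so does the quotient of almost every orbit. The stabilizers are
compact, and so $\Delta\backslash G$ has finite Haar measure.
\end{proof}

Let $G^\circ$ be the identity component of $G$, and let $\g$ be its Lie algebra. Then $\Delta\cap G^\circ$ is a lattice in $G^\circ$, the subgroup
$\tD\cap G^\circ$ is dense in $G^\circ$, and $\Delta G^\circ$ has finite index in $G$.

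\subsection{} \emph{Bounded forms.}\label{subsec:bounded}
Call a holomorphic $m$-canonical form $\omega$ on $\Omega$ \emph{bounded} if $|\omega|^{2/m}/\Psi$ is bounded. The group $G$ acts on the bounded forms, and the
$\omega_i$ are among them. Let $\Delta'\subseteq\Delta$ have finite index. By \ref{subsec:measure}, a bounded $\Delta'$-invariant form has at most logarithmic poles
at the boundary of the finite cover $\Delta'\backslash\hU$ of $U$. So such forms are algebraic, and those of a given weight form a finite-dimensional space.

\begin{lemma}\label{lem:index}
Let $\Delta^+$ run over the subgroups of $G$ that contain $\Delta$ with finite index. Then the indices $[\Delta^+:\Delta]$ are bounded.
\end{lemma}
\begin{proof}
Choose $\Delta'\subseteq\Delta$ normal and of finite index in $\Delta^+$. Let $K'$ be the field of ratios of bounded $\Delta'$-invariant forms of equal weight. It
is a Galois extension of $K$, \'etale over $U$, and $\Delta$ maps onto its Galois group. The group $\Delta^+$ acts on $K'$. An element that acts trivially on $K$
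agrees with a deck transformation on some open set, so it lies in $\Delta$. Hence the image of $\Delta^+$ in $\Aut(K')$ has order $[\Delta^+:\Delta][K':K]$.

By Hacon--McKernan--Xu \cite{HMX}, the birational automorphism group of an $n$-fold of general type has order at most $c_n$ times its canonical volume, where
$c_n$ depends only on $n$. The canonical volume of $K'$ is at most $[K':K]\vol(K_{\bar U}+\partial U)$. So $[\Delta^+:\Delta]\leq c_n\vol(K_{\bar U}+\partial U)$.
\end{proof}

\begin{proposition}\label{pro:semisimple}
The group $G^\circ$ is semisimple and has no compact factors.
\end{proposition}
\begin{proof}
Let $C$ be the largest compact connected semisimple normal subgroup of $G^\circ$. It is normal in $G$. Its outer automorphism group is finite, so $\Delta$
permutes its irreducible representations with finite orbits. For each orbit, the sum of the isotypic projections preserves the space of bounded
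$\Delta$-invariant forms of weight $m_0$. This space is finite-dimensional, so each $\omega_i$ has only finitely many nonzero isotypic components. Thus for
$z\in\hU$, the functions $g\mapsto(g^*\omega_i)(z)$ on $C$ extend to regular functions on the complexification $C_\bC$. They define a rational map from $C_\bC$ to $X$
whose image contains the image of $z$. The variety $C_\bC$ is rational and $X$ is not uniruled, so this map is constant for very general $z$. Hence $C$ fixes a
dense set of points, and $C$ is trivial.

It follows that $\Delta$ meets the nilradical of $G^\circ$ in a cocompact lattice, by Mostow's theorem (in the form of \cite{Geng}, Theorem 1.3). Suppose the
nilradical is nontrivial. Let $T$ be its maximal compact torus if that is nontrivial, and its center otherwise. Then $T$ is a nontrivial connected abelian group,
normal in $G$, and $\Delta\cap T$ is cocompact in $T$ (\cite{Raghunathan}, chapter II). For $j\geq1$, the group $\Delta\cdot\{g\in T: g^j\in\Delta\}$ contains $\Delta$ with
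index $j^{\dim T}$. This contradicts \ref{lem:index}. So the nilradical is trivial, and hence so is the radical.
\end{proof}

\subsection{} \emph{Arithmeticity.}\label{subsec:arithmetic}
Let $\rho\colon G\to\Aut(\g)$ be the adjoint representation, and let $D$ be the symmetric space of $\g$. By the Borel density theorem, $\rho(\Delta\cap G^\circ)$ is a
lattice in $\rho(G^\circ)$ with discrete normalizer (\cite{Raghunathan}, 5.17). So it has finite index in $\rho(\Delta)$. Its commensurator contains the dense subgroup
$\rho(\tD\cap G^\circ)$. By Margulis's commensurator criterion (\cite{Margulis}, chapter IX), $\rho(\Delta)$ is therefore an arithmetic lattice.

\begin{proposition}\label{pro:period}
The space $D$ is Hermitian, and for a suitable invariant complex structure there is a $G$-equivariant holomorphic submersion $\phi\colon\Omega\to D$.
\end{proposition}
\begin{proof}
We use a theorem of T.~Mochizuki (\cite{TM1}, appendix), which refines work of Jost and Zuo. Given a Zariski dense representation of the fundamental group of a smooth
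quasi-projective variety in a real semisimple algebraic group, there is a unique equivariant map to the symmetric space that is pluriharmonic, tame and pure imaginary.
These conditions are preserved under pull back by morphisms of varieties (\cite{TM2}, 25.29).

Apply this to the finite cover of $U$ defined by the subgroup $\Delta\cap\rho^{-1}\rho(G^\circ)$. We obtain a map $\phi\colon\hU\to D$. For $h\in\tD$, both $\phi$ and
$\rho(h)^{-1}\phi h$ are maps of this kind, for the same representation, on a Zariski open subset of a further finite cover. So they agree. Hence $\phi$ extends to a
$\tD$-equivariant map on $\Omega$. By continuity it is $G$-equivariant, and so it is a submersion.

To prove the rest, we may replace $D$ by one irreducible factor. Let $\mathfrak m$ be its complexified tangent space at $\phi(z)$, viewed inside $\g_\bC$, and let
$\mathfrak w\subseteq\mathfrak m$ be the image of the Higgs field $\theta=\partial\phi$ at $z$. Pluriharmonicity says that $\theta$ is closed for the metric connection, and it
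gives $[\mathfrak w,\mathfrak w]=0$. Since $\phi$ is a submersion, we have $\mathfrak w+\bar{\mathfrak w}=\mathfrak m$. If $D$ is not the hyperbolic plane, then by Carlson--Toledo
(\cite{CT}, section 4), an abelian subspace of $\mathfrak m$ of at least half the dimension exists only if $D$ is Hermitian, and it is then the holomorphic tangent space
for one of the two invariant complex structures. Since $\Omega$ is connected, the structure does not depend on $z$.

If $D$ is the hyperbolic plane, then $\mathfrak w$ is a line, and we must show that it is isotropic. Suppose it is not, on some open set. There we can write
$\theta=\eta\otimes e$, where $\langle e,e\rangle=1$. Pairing the equation $d\eta\otimes e-\eta\wedge\nabla e=0$ with $e$ gives $d\eta=0$. The $1$-form $\eta$ is determined up to
sign, so it is invariant under $\g$. Hence $\eta(\xi)$ is locally constant for all $\xi\in\g$, and it vanishes for $\xi\in[\g,\g]=\g$. Then $d\phi=\theta+\bar\theta$ vanishes along
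the orbits, which contradicts equivariance.
\end{proof}

\subsection{} \emph{Proof of \ref{thm:shimura}: uniformization.}\label{subsec:proof-shimura}
Choose a normal subgroup $\Delta'\subseteq\Delta$ of finite index such that $\rho(\Delta')$ is torsion free. Put $U'=\Delta'\backslash\hU$ and $S'=\rho(\Delta')\backslash D$. By
Borel's theorem \cite{Borel}, the map $U'\to S'$ induced by $\phi$ is algebraic. Embed $\bC(U')$ in $M$ over $K$.

Consider the field of functions in $L$ that are locally constant on the fibers of $\phi$. It is preserved by $\tD$, hence by the closure $\sG$ of $\Delta$, and hence by $H$. It
contains the $\Delta$-invariant elements of $\bC(S')$, and its transcendence degree is at most $\dim D$. So its algebraic closure $M'$ is that of $\bC(S')$, and $M'$ is preserved
by the lifts of $\sigma$.

Let $N\subseteq L$ be the fixed field of $\Delta\cap\ker\rho$. This group centralizes $G^\circ$, so it is normal in $\Delta G^\circ$. Thus $N$ is preserved by $\sG$ and by a subgroup
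of finite index in $\tD$. Since $H=\tD\sG$, its $H$-orbit is finite, and so $N$ is preserved by a positive power of each lift of $\sigma$. On the other hand, $\Delta$ acts on $N$
through $\rho(\Delta)$. So every finite subextension of $N/K$ is split by the pull back to $U'$ of a finite \'etale cover of $S'$. Therefore $NM'\subseteq\bC(U')M'$, and $NM'$ is
finitely generated over $M'$. By exactness, $NM'=M'$. Since $K\subseteq N$, we conclude that $M'=M$ and $\dim D=n$.

Now $\phi$ is an equivariant local isomorphism. So the $G^\circ$-orbits in $\Omega$ are open, $G^\circ$ is transitive, and $\phi$ is a covering map. As $D$ is simply connected,
$\phi$ is an isomorphism. Thus $\Delta$ is an arithmetic lattice in $\Aut(D)$, and $U\to S=\Delta\backslash D$ is an injective algebraic map. It is therefore an open immersion, and
$K=\bC(S)$.

\subsection{} \emph{Proof of \ref{thm:shimura}: Hecke correspondences.}\label{subsec:proof-hecke}
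Let $L_1\supseteq L$ be a tower over a level $K_1\supseteq K$, and use the subscript $1$ for the objects attached to it. We claim that the rational map from $S_1$ to $S$ is induced
by an isomorphism $D_1\to D$.

Since the Galois groups permute the leaves transitively, we may assume that $\hU_1$ lies over $\hU$, after shrinking $U_1$. This gives a holomorphic map $\pi$ to $D$ from the
complement of an analytic subset of $D_1$. As $D$ is a bounded convex domain, $\pi$ extends to a map $D_1\to D$, by Riemann's extension theorem and the maximum principle. It is
equivariant for the restriction map $\tD_1\to\tD$. So the pull back of the Bergman metric of $D$ is invariant under $\tD_1$, and hence under the transitive group $G_1$. It is
generically nondegenerate, so it is a complete metric. Thus $\pi$ is a covering map, which proves the claim.

Now let $\psi$ be any lift. It transports the uniformization of $(L,K)$ to one of $(\psi L,\psi K)$. Take $L_1=L\cdot\psi L$ and $K_1=K\cdot\psi K$. By the claim, the rational maps from
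$S_1$ to $S$ given by $s$ and $\psi(s)$ are induced by isomorphisms $\pi,\pi'\colon D_1\to D$. Then $\pi'\pi^{-1}$ commensurates $\Delta$, and $(s,\psi(s))$ lies on the image of its graph.
\qed

\section{The main theorems}\label{sec:main}

We return to a $\Lambda$-variety $Z$ and its field $M$.

\subsection{} \emph{Proof of theorem A.}
By \ref{pro:exact}(a) and \ref{thm:tower}, the lifts of $\sigma$ are exact and a tower exists. So \ref{subsec:M1} and \ref{pro:toric} give a stable subfield $M_1$ and a transcendence
basis $u$ satisfying (c). The field $M_1$ has an admissible level that is not uniruled. By \ref{subsec:stable}, we can apply \ref{pro:abelian} and \ref{pro:base} to it. This gives a
stable subfield $M_0$ with an admissible level of general type, and a point $a$ satisfying (b). Finally, apply \ref{thm:shimura} to $M_0$ to get $S$ and $s$ satisfying (a).
\qed

\subsection{} \emph{Proof of theorem B.}
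For a lift $\psi$, the ratio $\deg\psi=[K\cdot\psi K:\psi K]/[K\cdot\psi K:K]$ is independent of the level $K$. So it is multiplicative and depends only on the image of $\psi$ in $\Gamma$.
Compute it with $K=K_0(a,u)$, where $K_0$ is a level of $M_0$ over which $A$ is defined. The extensions $K_0\subseteq K_0(a)\subseteq K$ are regular, so $\deg\psi$ is a product of three
factors. The factor coming from $K_0$ is $1$, because the two projections of a Hecke correspondence preserve volume locally and hence have the same degree. Therefore, with $g=\dim A$,
\begin{equation}\label{eq:degree}
\deg\psi=\frac{\deg\varphi}{r^{2g}}\cdot\frac{\deg\chi}{r^{t}}.
\end{equation}

Let $K_1\supseteq K$ be a level preserved by $\Gal(M/F)$. After replacing $s,A,a,u$ and these levels by their images under a lift, we may assume $K_1\cap F\subseteq F_0$. After enlarging
$K_1$, we may assume $K_1\cap F$ is the fraction field of $B\otimes_R\bC$, where $B$ is a finitely generated $R$-algebra of functions on the affine open subscheme in (ii), containing $x$.
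Then $K_1$ is Galois over this field, and $\Gal(M/F)$ maps onto the Galois group.

Spread all this out over a finitely generated $R$-algebra $R_1\subset\bC$. We obtain smooth models $Y$ of $K_1$ and $Y_0$ of $K_0$ with geometrically integral fibers, an abelian scheme
$A$ over $Y_0$, and a smooth map $Y\to A\times\Gm^t$. We can arrange that $Y$ is a finite \'etale Galois cover of $\Spec B_{R_1}[1/h]$ and is finite over $\Spec R_1[x,1/h]$, for some
$h\in R_1[x]$ that is nonzero in every fiber.

For all but finitely many $\p$, there is a maximal ideal of $R_1$ over $\p$. Let $Q=N\p^j$ be the order of its residue field, and let $\mathrm{Fr}$ denote the $Q$-th power Frobenius map.
Choose a valuation $v$ of $\bC$ centered at this ideal, and extend it to $M$ as in \ref{subsec:valuations}. The tautological point $y\in Y(M)$ is $v$-integral, and it reduces to a generic
point $\bar y$ of $Y_\kappa$. Let $\psi$ be a lift of $\psi_\p^{\,j}$. By (\ref{eq:congruence}), the point $\psi(y)$ is integral, and its reduction has the same image in $\Spec B_{R_1}$ as
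$\mathrm{Fr}(\bar y)$. After composing $\psi$ with an element of $\Gal(M/F)$, we may assume that $\psi(y)$ reduces to $\mathrm{Fr}(\bar y)$.

Then $A$ and $\psi A$ have good reduction at $v$, and relations (b) and (c) reduce to
\[
r\,\mathrm{Fr}(\bar a)=\bar\varphi(\bar a)+\bar b,\qquad \bar u^{\,rQ}=\chi(\bar u)\cdot\bar c.
\]
Here $\bar a$ is generic over the residue field of $M_0$, and $\bar u$ is generic over that of $M_1$. So $\bar\varphi=r\,\mathrm{Fr}$, and $\chi$ is the $rQ$-th power map. By (\ref{eq:degree}),
we have $\deg\psi_\p^{\,j}=Q^{g+t}$. Since $g+t=n-\dim S$, the theorem follows.
\qed

\subsection{} \emph{Proof of corollary C.}
Let $B$ be the ring of elements of $\bZ[[q_1,\dots,q_n]]$ that are algebraic over $\bQ(f)$. For each of the given primes, $B$ is stable under $\psi_p$ and under
$b\mapsto(\psi_p(b)-b^p)/p$. The ring $B\otimes\bC$ is a subring of $\bC[[q_1,\dots,q_n]]$, so it is a domain. For all but finitely many $p$, the Jacobian is nonzero modulo $p$, and so the
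$f_i$ are algebraically independent modulo $p$. Thus $\Spec B$ is a $\Lambda$-variety of dimension $n$ for these primes. The finitely many remaining $\psi_p$ are injective and commute with
the others. So we may add them to $\Gamma$ as generators; since $\sigma$ and the prime in \ref{lem:transverse} can be chosen among the others, the proofs are unchanged. By hypothesis
$\deg\psi_p=1$, so theorem B gives $\dim S=n$. Now apply theorem A.
\qed

\subsection{} \emph{Finitely many primes do not suffice.}
Let $E$ be a finite set of prime numbers. Choose $f\in\bZ[x]$ of degree at least $2$ with $f\equiv x^p\bmod p$ for all $p\in E$. After adding a large multiple of $\prod_{p\in E}p$, we may
assume that $f$ has a critical point with infinite orbit. Let every $\psi_p$ be $f$. Then the conclusion of theorem A fails. Case (a) is excluded because $\deg\psi_p\neq1$. In cases (b) and
(c), there would be a nonzero $\eta\in\Omega_{M/\bC}$ with $\psi\eta\in\bC\eta$. The field $J=\bC(x,\eta/dx)$ would then equal $\bC(x)\otimes_{\bC(f)}\psi J$, and so the norm of $\eta$ would be a
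rational pluricanonical eigenform of $f$. But such a form vanishes at the critical point and at all of its infinitely many iterated preimages.

It would be interesting to know what happens when $E$ is infinite but the dimension is allowed to drop modulo $p$, as it does for quasi-modular forms.

\end{document}
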